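\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Le}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\car{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal E}
\newcommand\cB{\mathcal B}
\newcommand\cK{\mathcal K}
\newcommand\cR{\mathcal R}
\newcommand\cN{\mathcal N}
\newcommand\sT{\mathsf T}
\newcommand\sK{\mathsf K}
\newcommand\HS{\mathrm{HS}}
\newcommand\Sine{\mathrm{Sine}_1}

\begin{document}

\title[GOE statistics for the Anderson model]{GOE eigenvalue statistics for the Anderson model at fixed weak disorder}
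\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model in dimension $d\ge3$ with a uniformly distributed potential and a small, fixed coupling constant. For almost every energy in an interval of absolutely continuous spectrum, we prove that the unfolded eigenvalues converge, along a geometric sequence of tori, to the bulk point process of the Gaussian orthogonal ensemble. A single operator thus has Poisson statistics near its spectral edge and random matrix statistics inside its band. We deduce this from a universality theorem for a deterministic matrix perturbed by a small random diagonal, whose proof rests on
\begin{itemize}
\item a local law reaching the scale of the level spacing;
\item the fact that individual eigenvectors have Gaussian fourth moments.
\end{itemize}
For the Anderson model, the hypotheses of that theorem are supplied by the multiscale construction in OpenAI's recent proof of absolutely continuous spectrum, which we quote.
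\end{abstract}
\maketitle

\section{Introduction}
The eigenvalues of the Anderson model in a large box are expected to tell its two phases apart. Where the states are localized, the unfolded eigenvalues should form a Poisson process. Where they are extended, the eigenvalues should follow the statistics of the Gaussian orthogonal ensemble (GOE) \cite{Ef,AS}.

The first half of this prediction is well understood. It goes back to Molchanov \cite{Mo} and Minami \cite{Mi}. Germinet and Klopp \cite{GK1,GK2} proved it throughout the localized regime, under a weak lower bound on the integrated density of states, and obtained the level spacing distribution. Singular potentials in dimension one are treated in \cite{Han}.

The second half is known for models with more randomness. These include band matrices whose width grows with the volume (e.g.\ \cite{XYYY,YY,DYYY}) and the Anderson model on a random regular graph \cite{OAI2}. On $\Z^d$, diffusion was established up to times polynomial in the inverse coupling \cite{ESY,BDH}. Very recently, OpenAI \cite{OAI} proved that there is absolutely continuous spectrum at fixed weak disorder when $d\ge3$. On a torus of side $L$, the estimates behind that result resolve energies down to $L^{-1/20}$, whereas the eigenvalues are $L^{-d}$ apart.

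In this article we prove GOE statistics for the Anderson model itself, with the disorder held fixed as the volume tends to infinity. We know of no earlier result of this kind. The construction of \cite{OAI} reveals the leading binary digits of the potential and takes care of the rare regions where perturbation theory fails. We start where it has done so, and show that the remaining digits produce GOE statistics. This takes three steps.

The first is a local law down to the level spacing. We follow the same three quantities as \cite{OAI}: the entrywise square of the resolvent, the fourth moments of its rows (already central in \cite{BDH}), and the Dirichlet form defined by its squared moduli. Our way of turning such forms into martingales is borrowed from the analysis of randomized Gaussian elimination by Kyng and Sachdeva \cite{KS}.

The second step is the main one. Diagonal noise moves the eigenvalues like Dyson Brownian motion if the eigenvectors have Gaussian fourth moments. Such information is usually obtained from a mean field Gaussian component \cite{BY}, which is absent here. We first show that the fourth cumulant tensor of a mesoscopic family of eigenvectors is small in mean square. We then pass to individual eigenvectors by comparing two independent copies of the last bit of noise. The loop equations follow, and these identify the limit by a theorem of Bourgade and Huang \cite{BH}.

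The third step concerns the rare regions, which could carry long lived states and add a Poisson component to the statistics. We exclude this using absolute continuity.

\section{Main results}
On $\ell^2(\Z^d)$, $d\ge3$, let
\[
(H\psi)(x)=-\sum_{|y-x|=1}\psi(y)+\lambda V_x\psi(x),
\]
where the $V_x$ are independent and uniform on $[-1,1]$. We write $\cN$ for the integrated density of states. Let $\Lambda=(\Z/L\Z)^d$ and $N=|\Lambda|$. Let $H_\Lambda$ be the same operator on $\Lambda$, and $E_1\le\dots\le E_N$ its eigenvalues. We denote by $I_d$ the energy interval of \cite{OAI}. Thus $I_3=(-6+e_2/2,-6+e_2)$ for a certain constant $e_2\in(0,1/100)$, and $I_d=-2d+(1/200,1/100)$ for $d\ge4$.

\smallskip
\noindent Notations: $\Sine$ is the bulk point process of the GOE, with intensity $1$. Point processes converge in law for the vague topology. The symbols $\lesssim$ and $\asymp$ hide constants independent of $N$. Functions are identified with diagonal matrices and extended by zero, and $e_x$ is the basis vector at $x$.

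\subsection{Local spectral statistics in the metallic regime}
The mean density of eigenvalues of $H_\Lambda$ near $E$ is measured by
\[
n_\Lambda(E)=\frac1{\pi N}\,\E\im\tr\,(H_\Lambda-E-iN^{-3/10})^{-1}.
\]

\begin{Th}\label{th:main}
Let $d\ge3$. There is $\lambda_d>0$ such that, for every $\lambda\in(0,\lambda_d)$ and Lebesgue almost every $E\in I_d$, the following holds as $L=4^{20k}\to\infty$.
\begin{enumerate}
\item One has $n_\Lambda(E)\asymp1$, and $\sum_j\delta_{Nn_\Lambda(E)(E_j-E)}$ converges to $\Sine$.
\item If $d=3$, then $n_\Lambda(E)\to\cN'(E)$, and the unfolded process
\[
\Xi(E,\Lambda)=\sum_j\delta_{N(\cN(E_j)-\cN(E))}
\]
converges to $\Sine$.
\end{enumerate}
\end{Th}

\noindent For the same $\lambda$, the operator is localized near the bottom of its spectrum (see e.g.\ \cite{AW}). There, by \cite{GK2}, $\Xi(E,\Lambda)$ converges to a Poisson process whenever $\cN'(E)>0$, hence for $d\cN$-almost every $E$. So both predicted statistics occur for one and the same operator.

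\begin{Rem}
We do not treat all side lengths. The sequence $L=4^{20k}$ and the interval $I_d$ are those for which the construction of \cite{OAI} is written, and they enter only through Theorem~\ref{th:OAI} below. The exceptional set of energies in (1) comes only from Lemma~\ref{le:quasi}.
\end{Rem}

\subsection{Universality for small diagonal perturbations}
Theorem~\ref{th:main} follows from a statement in which no geometry appears.

\begin{Def}\label{def:state}
Fix $\beta\in(0,1/100]$ and $C_0>0$. Consider the following data:
\begin{itemize}
\item a set $\Lambda$ with $N$ elements and a subset $A$ with $|A|\ge N/2$;
\item a real symmetric matrix $H_0$ on $\C^\Lambda$ whose block on $\Lambda\setminus A$ is invertible;
\item $t\in[N^{-1/100},N^{-\beta}]$, and $r\in\C^A$ with $|r_x|\le C_0$ and $p_x:=\im r_x\ge1/C_0$;
\item a real orthogonal projection $P$ whose range contains $\C^A$.
\end{itemize}
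They form a \emph{metallic state} if $g=(H_0-tr)^{-1}$ has the following properties.
\begin{description}
\item[(H1)] $g_{xx}=r_x$ for $x\in A$.
\item[(H2)] The matrix $(tg_{xy}^2)_{x,y\in A}$ has norm at most $1/3$, and $t\sum_{y\in A}|g_{xy}|^4\le N^{-\beta}$ for $x\in A$.
\item[(H3)] Every $f:A\to\R$ such that
\begin{equation}\label{eq:D}
\mathcal D(f):=\frac{t^2}2\sum_{x,y\in A}p_xp_y|g_{xy}|^2(f_x-f_y)^2\le1
\end{equation}
is a sum $c+f_1+f_2$ with $c$ constant, $\|f_1\|_\infty\le N^{-\beta}$ and $\sum_x tp_x^2f_2(x)^2\le1+N^{-\beta}$.
\item[(H4)] $\|P\psi\|\le N^{1/16}(\|\car_A\psi\|+\|H_0\psi\|)$ for all $\psi\in\C^\Lambda$.
\end{description}
\end{Def}

\noindent Assumption (H3) is a Sobolev inequality, which says that the system conducts well. Assumption (H4) is void if $A=\Lambda$.

\begin{Th}\label{th:univ}
Consider a sequence of metallic states with $N\to\infty$. Let $(X_x)_{x\in A}$ be independent and uniform on a common symmetric interval, with variance $t(1+O(N^{-\beta}))$. Set $\rho=\tr(P\im g)$.
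\begin{enumerate}
\item The points $\rho/(\pi y)$, where $y$ runs over the nonzero eigenvalues of the matrix $P(H_0+X)^{-1}P$, converge to $\Sine$.
\item $\rho^{-1}\im\tr P(H_0+X-iN^{-3/10}P)^{-1}\to1$ in probability.
\end{enumerate}
\end{Th}

\noindent When $P=1$, the points in (1) are the rescaled eigenvalues of $H_0+X$.

\subsection{The results we quote}
Besides standard tools, we use two recent preprints. The first characterizes $\Sine$. We need only the following special case.

\begin{Th}[{\cite[Theorem 1.9]{BH}}]\label{th:BH}
For each $N$, let $(\mu_j)$ be at most $N$ random real points, let $b_N\in\R$, and set $m(\zeta)=\sum_j(\mu_j-\zeta)^{-1}+b_N$. Given $\zeta_1,\dots,\zeta_n$, write $F=\prod_{l=2}^nm(\zeta_l)$, and $F_l$ for this product without its factor $m(\zeta_l)$. Assume that for every $n\ge1$, uniformly for $\zeta_1,\dots,\zeta_n$ in compact subsets of $\C\setminus\R$,
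\begin{equation}\label{eq:loop}
\E\Big[\big(m'(\zeta_1)+m(\zeta_1)^2+1\big)F+2\sum_{l=2}^nF_l\,\partial_{\zeta_l}\frac{m(\zeta_1)-m(\zeta_l)}{\zeta_1-\zeta_l}\Big]\to0 .
\end{equation}
Then $\sum_j\delta_{\mu_j/\pi}$ converges to $\Sine$.
\end{Th}

\noindent The second is not needed for Theorem~\ref{th:univ}.

\begin{Th}[\cite{OAI}]\label{th:OAI}
Let $d\ge3$ and let $\lambda>0$ be small enough. Almost surely, the spectrum of $H$ in $I_d$ is purely absolutely continuous.

Moreover, let $E\in I_d$ and $L=4^{20k}$. There are a number $t\asymp L^{-1/40}$ and, on an extension of the probability space, a $\sigma$-field $\mathcal F$ and an event $\mathcal Z\in\mathcal F$ with $\P(\mathcal Z)\to1$. There are also $\mathcal F$-measurable $A\subset\Lambda$, $r\in\C^A$ and a real symmetric matrix $H_0$, such that the following holds on $\mathcal Z$, with $g=(H_0-tr)^{-1}$ and $p=\im r$.
\begin{enumerate}
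\item[(a)] $H_\Lambda-E=H_0+X$ with $X$ diagonal and supported on $A$. Given $\mathcal F$, the $(X_x)_{x\in A}$ are independent and uniform on a common symmetric interval, with variance $t(1+O(t))$. The block of $H_0$ on $\Lambda\setminus A$ is invertible.
\item[(b)] $|A|\ge N/2$, and $g_{xx}=r_x$, $|r_x|\le C$, $p_x\ge1/C$ for $x\in A$.
\item[(c)] $\|(tg_{xy}^2)_{x,y\in A}\|\le1/3$, and $t\sum_{y\in A}|g_{xy}|^4\le t^{1/100}$ for $x\in A$.
\item[(d)] Let $\mathcal L^+$ be the pseudoinverse of the graph Laplacian of $\Lambda$, and let $\kappa_0=5\cdot10^{-5}$. For $f,y\in\R^A$ with $\sum_xy_x=0$,
\[
\Big(\sum_xy_xf_x\Big)^2\le\mathcal D(f)\Big((1+t^{\kappa_0})\sum_x\frac{y_x^2}{tp_x^2}+C\langle y,\mathcal L^+y\rangle\Big).
\]
\item[(e)] Two sites joined by a path all of whose edges touch $\Lambda\setminus A$ are at distance at most $2t^{-1.03}$.
\end{enumerate}
\end{Th}

\noindent The first assertion is the main theorem of \cite{OAI}. The second is not a separate theorem there. It is the state produced by the induction of that paper, as set out in \cite[\S\S2.1--2.4]{OAI}, read at the boundary of stage $\lfloor k/2\rfloor+2$. This is after the cutoff at which no pending site may remain. The field $\mathcal F$ is the retained history, and $\mathcal Z$ is the event that the construction has not aborted. Point (a) is the conditional freshness lemma of \S2.2, together with the invertibility noted in \S2.3. Points (b)--(e) are among the bounds carried between stages: (d) is the third comparison of inverse forms in \S2.4, and (e) is the bound on the pseudodistance $d_T$ when $d_T=0$. We take these as given and do not reprove them.

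\smallskip
The paper is arranged as follows. Section~\ref{sec:law} proves the local law, and Section~\ref{sec:vec} describes the eigenvectors. Section~\ref{sec:stat} derives the loop equations and then Theorems~\ref{th:univ} and~\ref{th:main}.

\section{The proof of the local law}\label{sec:law}
\subsection{Normalization and statement}
Fix a metallic state. Extend $p$ by $1$ outside $A$, so that it commutes with $P$. We replace $H_0$, $X$, $g$ and $r$ by $p^{1/2}H_0p^{1/2}$, $pX$, $p^{-1/2}gp^{-1/2}$ and $r/p$, keeping the same letters. For $x\in A$ we set
\[
\sigma_x=tp_x^2,\qquad\Omega=\sum_{x\in A}\sigma_x\asymp Nt,\qquad\nu_x=\frac{\sigma_x}\Omega\asymp\frac1N,\qquad\text{and}\qquad Q=\frac{pP}\rho .
\]
Then $g=(H_0-\sigma r)^{-1}$, and $g_{xx}=r_x=\alpha_x+i$ with $\alpha_x$ real and bounded. We constantly use the Ward identity: if $G=(Y_1-iY_2)^{-1}$ with $Y_1,Y_2$ real symmetric, then $\im G=G^*Y_2G$. As $\rho\gtrsim N$, we have
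\begin{equation}\label{eq:norm}
\sum_{y\in A}\sigma_y|g_{xy}|^2=1\quad(x\in A),\qquad\tr(Q\im g)=1,\qquad\|Q\|\lesssim1/N.
\end{equation}
If $G=(H_0+Y)^{-1}$ with $Y$ diagonal, bounded and supported on $A$, then (H4) gives
\begin{equation}\label{eq:H4}
\|Q^{1/2}G\phi\|\lesssim N^{1/16}\big(\|\nu^{1/2}G\phi\|+N^{-1/2}\|\phi\|\big).
\end{equation}

We write $Y\prec Z$ if $\P(|Y|>N^cZ)\le N^{-C}$ for all $c,C>0$ and all large $N$. We set
\[
M=N^{\beta/100},\qquad\delta=\delta(\eta)=\eta^{-1/2}+M^{-1}.
\]
Given a matrix $G$, let $\sT$ and $\sK$ be the integral operators on $L^2(A,\nu)$ with kernels $|G_{xy}|^2$ and $G_{xy}^2$. Let $\mathsf E$ be the orthogonal projection on the constants.

\begin{Pro}\label{pro:law}
Let $(X_x)_{x\in A}$ be any independent real random variables with $|X_x|\lesssim\sqrt t$ and $|\E X_x|+|\E X_x^2-\sigma_x|\lesssim N^{-\beta}t$. Let $N^c\le\eta\le N^{1/2}$ for some $c>0$, let $\Gamma=0$ or $\Gamma=N^{-3/10}\rho Q$, and set $G=(H_0+X-i\eta\nu-i\Gamma)^{-1}$.
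\begin{enumerate}
\item $\max_{x,y\in A}|G_{xy}-g_{xy}|\prec\delta$.
\item If $\eta\ge N^{1/4}$, then $\tr(Q\im G)-1\prec\delta$.
\item If $\Gamma=0$ and $\eta\le M^2$, then $\|\eta\sT-\mathsf E\|+\|\eta\sK\|\prec\eta^{-1/3}$.
\end{enumerate}
\end{Pro}

\noindent In these units the level spacing corresponds to $\eta\asymp1$. The rest of this section proves the proposition. We put $\eps=\delta^{2/3}$, and note that $\sqrt t\le N^{-\beta/2}\le\delta^{50}$.

\subsection{Revealing the potential}
We reveal the $X_x$ one at a time, in uniformly random order. When $U\subset A$ is the set of unrevealed sites, we let $G$ be the inverse of
\[
H_U=H_0+X\car_{A\setminus U}-(\sigma r-i\eta\nu)\car_U-i\eta\nu-i\Gamma .
\]
For $U=\emptyset$ this is the matrix in the proposition. Revealing $u\in U$ changes $G$ into
\begin{equation}\label{eq:step}
G'=G-\xi\,Ge_ue_u^TG,\qquad\xi=\frac{b}{1+bG_{uu}},\qquad b=X_u+\sigma_ur_u-i\eta\nu_u .
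\end{equation}
When we discuss one step, $\E$ is the average over $X_u$ alone, and $\Delta_uZ$ is the increment of a process $Z$ if $u$ is the site chosen.

\begin{Le}\label{le:mart}
Let $Z$ be adapted, with values in complex symmetric matrices of size $O(N)$, and let $\vartheta>0$ be deterministic. Assume that at every step before a stopping time, and for all values of $(X_u)_{u\in U}$,
\[
\Big\|\sum_{u\in U}\E\Delta_uZ\Big\|\prec\vartheta,\qquad\Big\|\sum_{u\in U}(\Delta_uZ)^*\Delta_uZ\Big\|\prec\vartheta^2 .
\]
Then, up to and including that time, $Z$ differs from its initial value by $\prec\vartheta$. For real scalar $Z$, an upper bound on the first sum suffices for an upper bound on $Z$.
\end{Le}
\begin{proof}
Stop also when a hypothesis fails by a factor $N^c$. The site $u$ is uniform in $U$ and $\sum_{n\le N}1/n\lesssim\log N$. So the total drift is $\lesssim N^c\vartheta\log N$, the predictable variation is $\lesssim N^c\vartheta^2\log N$, and the jumps are $\lesssim N^c\vartheta$. The matrix Freedman inequality \cite{Tr} concludes the proof.
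\end{proof}
We refer to the two sums in the lemma as the \emph{drift} and the \emph{variation}.

We now split the absorption $-\im H_U$ into rank one pieces, called ports. Let $A'$ be a second copy of $A$. The \emph{site ports} are the elements of $A\sqcup A'$. The two ports at $x$ have weights $\omega_x=(\Omega-\eta)\nu_x$ and $\omega_{x'}=\eta\nu_x$, and a port $i$ at $x$ has vector $v_i=\sqrt{\omega_i}e_x$. If $\Gamma\neq0$, we add \emph{extra ports} whose vectors are the columns of $\Gamma^{1/2}$. All ports except those in $A\setminus U$ are \emph{open}, so that $-\im H_U=\sum_{i\text{ open}}v_iv_i^T$.

For open ports let $S_{ij}=v_i^TGv_j$. The Ward identity gives $\im S=S^*S$, and hence
\begin{equation}\label{eq:ward}
\|S\|\le1,\qquad\sum_{i\text{ open}}|v_i^TGe_x|^2=\im G_{xx}.
\end{equation}
A \emph{test function} is a function on the ports that vanishes on the extra ports. We use the bilinear pairing $\langle f,h\rangle=\sum\omega_if_ih_i$ and the weighted $\ell^2$ and $\ell^1$ norms $\|f\|_\omega$, $\|f\|_{1,\omega}$. Summing over open ports, we define
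\[
\cE(f,h)=\frac12\sum_{i,j}|S_{ij}|^2(f_i-f_j)(h_i-h_j),\qquad
\cB(f,h)=\sum_i\omega_if_ih_i-\sum_{i,j}S_{ij}^2f_ih_j,
\]
for real and complex test functions respectively. We write $\cE(f)=\cE(f,f)$, and $\cE_0,\cB_0$ for the initial forms.

\begin{Le}\label{le:init}
For $U=A$, one has $\|\car_A(G-g)\car_A\|\lesssim N^{-3/20}$, $\tr(Q\im G)=1+O(N^{-3/100})$, and $|\cB_0(f,h)-\langle f,h\rangle|\le(\frac13+o(1))\|f\|_\omega\|h\|_\omega$. Every real test function with $\cE_0(f)\le1$ can be written, on the set of all ports, as
\begin{equation}\label{eq:dec}
f=c+f_1+f_2,\qquad\|f_1\|_\infty\lesssim N^{-\beta},\qquad\|f_2\|_\omega\le1+o(1),
\end{equation}
where $c$ is constant and $f_2$ is a test function.
\end{Le}
\begin{proof}
If $\Gamma=0$ then $G=g$, and only \eqref{eq:dec} needs proof. Let $\bar f$ be the weighted average of $f$ over the two ports of each site. By \eqref{eq:norm}, $\cE_0(f)=\mathcal D(\bar f)+\|f-\bar f\|_\omega^2$. Apply (H3) to $\bar f$, and add to $f_2$ the function $f-\bar f$, which is orthogonal to it.

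Let $\Gamma\ne0$. From $\|\car_Ag\car_A\|\lesssim1/t$ and (H4) we get $\|Pg\car_A\|\lesssim N^{1/16}/t$ and $\|PgP\|\lesssim N^{1/8}/t$. Moreover,
\[
G-g=ig\Gamma^{1/2}(1-i\Gamma^{1/2}g\Gamma^{1/2})^{-1}\Gamma^{1/2}g,
\]
and the inverse is a contraction since $\im g\ge0$. Hence $\|\car_A(G-g)\car_A\|\lesssim N^{-3/20}$ and $\|P(G-g)P\|\lesssim N^{-3/100}$. The trace estimate follows, and so does the bound on $\cB_0$, by (H2) and Schur's test.

The extra ports contribute $\gtrsim N^{-3/10}t^{-1}\|f\|_\omega^2$ to $\cE_0(f)$, while
\[
\sum_{\text{site ports}}\omega_i\omega_j|(G-g)_{ij}|^2(f_i-f_j)^2\lesssim N^{-3/10}t\|f\|_\omega^2\lesssim t^2\cE_0(f).
\]
So \eqref{eq:dec} holds on the site ports, by the case $\Gamma=0$. As $\|f\|_\omega^2\lesssim N^{3/10}t$, the constant satisfies $|c|\lesssim N^{-\beta}$. We absorb it in $f_1$ and take $c=0$.
\end{proof}

\subsection{Controlling the two forms}
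At the step that reveals $u$, let $a_i=v_i^TGe_u$ for open $i\ne u$, and $a_u=0$. Then $S'=S-\xi aa^T$ on the remaining ports. Put
\[
\pi_uf=\|a\|^{-2}\sum_i|a_i|^2f_i,\qquad\mathcal V_u(f)=\sum_i|a_i|^2(f_i-\pi_uf)^2,\qquad\ell_u(f)=f_u-a^Tfa .
\]
We keep a record of the revealed sites by setting
\[
\hat\cE(f)=\cE(f)+\sum_{u\in A\setminus U}\omega_u\|a\|^2(f_u-\pi_uf)^2,\qquad
\hat\cB(f,h)=\cB(f,h)+\sum_{u\in A\setminus U}\omega_u\ell_u(f)\ell_u(h),
\]
each term being computed at the step that revealed $u$. For either form, a function $f$ on the open ports has an \emph{extension} $F$ on which all the recorded linear forms vanish: choose the values $F_u$ in reverse order. Expanding $S'=S-\xi aa^T$ gives
\begin{align}
\Delta_u\hat\cE(f,h)&=(|\xi|^2\|a\|^2-\omega_u)\mathcal V_u(f,h)-2\re\xi\sum_i(f_i-c)a_i(C_ha)_i,\label{eq:dE}\\
\Delta_u\hat\cB(f,h)&=\omega_u^2G_{uu}^2f_uh_u+(\omega_u-\xi^2)(a^Tfa)(a^Tha)+2\xi\sum_if_ia_i(Sha)_i .\label{eq:dB}
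\end{align}
Here $(C_h)_{ij}=\overline{S_{ij}}(h_i-h_j)$, so $\|C_h\|_\HS^2=2\cE(h)$. The constant $c$ is arbitrary, because $C_h$ is antisymmetric.

We stop the process as soon as one of the following bounds fails:
\begin{equation}\label{eq:stop}
\max_{x,y\in A}|G_{xy}-g_{xy}|\le\eps,\qquad\|\hat\cE-\cE_0\|\le\sqrt\eps,\qquad\|\hat\cB-\cB_0\|\le\sqrt\eps .
\end{equation}
The second norm is taken relative to the scalar product $\cE_0$ (modulo constants if $\Gamma=0$), and the third relative to $\|\cdot\|_\omega$. We shall improve all three bounds, so that with overwhelming probability the process is never stopped.

Let $D_x=G_{xx}-r_x$. Under \eqref{eq:stop}, expanding \eqref{eq:step} gives $|\xi|\lesssim\sqrt t$ and
\begin{equation}\label{eq:xi}
|\E\xi+\omega_uD_u|+|\E\xi^2-\omega_u|+\big|\E|\xi|^2-\omega_u\big|\lesssim tN^{-\beta/2}.
\end{equation}
Also $\|a\|^2=1+O(\eps)$. Say that $y$ is \emph{near} $x$ if $|g_{xy}|>\eps$. For the other pairs $|G_{xy}|\le2\eps$, and (H2) gives
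\begin{equation}\label{eq:near}
\sum_{y\text{ near }x}\sigma_y|G_{xy}|^4\lesssim N^{-\beta},\qquad\sum_{y\text{ near }x}\sigma_y|G_{xy}|^2\lesssim N^{-\beta/2},\qquad\max_{x,y\in A}t|G_{xy}|^4\lesssim N^{-\beta}.
\end{equation}

\begin{Le}\label{le:forms}
Up to the stopping time, $\|\hat\cE-\cE_0\|+\|\hat\cB-\cB_0\|\prec\eps$.
\end{Le}
\begin{proof}
The vectors $\sqrt{\omega_u}\,a$ are columns of $S$ with the diagonal deleted. Hence $\sum_u\omega_u\|Ca\|^2\le4\|C\|_\HS^2$ for every matrix $C$. For $f_1,f_2$ as in \eqref{eq:dec},
\[
\Big|\sum_i(f_1+f_2)_ia_i(Ca)_i\Big|^2\lesssim N^{-2\beta}\|Ca\|^2+\sum_{\text{site ports }i}|G_{iu}|^2|(Ca)_i|^2 .
\]
When $u$ is near $i$, we bound $|(Ca)_i|$ by $\|a\|$ times the norm of the $i$-th row of $C$, and use \eqref{eq:near}. This gives
\begin{equation}\label{eq:key}
\sum_{u\in U}\omega_u\sup_{f_1,f_2}\Big|\sum_i(f_1+f_2)_ia_i(Ca)_i\Big|^2\lesssim\eps^2\|C\|_\HS^2 .
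\end{equation}

Consider \eqref{eq:dE}. We have $\sum_u\omega_u\mathcal V_u(f)\le2\cE(f)\le4\cE_0(f)$. With $c=\pi_uf$, \eqref{eq:xi} bounds the drift at $(f,f)$ by
\[
C\eps\sum_u\omega_u\big(\mathcal V_u(f)+\mathcal V_u(f)^{1/2}\|C_fa\|\big)\lesssim\eps\cE_0(f).
\]
By \eqref{eq:dec} and \eqref{eq:near}, the nonnegative form $\omega_u\mathcal V_u$ has norm $\lesssim\sqrt t$. So the first term of \eqref{eq:dE} contributes $O(\sqrt t)$ to the variation. The second contributes $O(\eps^2)$, by \eqref{eq:key} with $C=C_h$.

Consider \eqref{eq:dB}. We have $|a^Tfa|\lesssim\|fa\|$, $\omega_u\|fa\|^2\lesssim\sqrt t\|f\|_\omega^2$ and $\sum_u\omega_u\|fa\|^2\lesssim\|f\|_\omega^2$. So the drift is $O(\eps)$, and the first two terms contribute $O(\sqrt t)$ to the variation. The last one contributes $O(\eps^2)$, by \eqref{eq:key} with $C=Sh$, since $\|Sh\|_\HS\lesssim\|h\|_\omega$. Lemma~\ref{le:mart} applies to both forms.
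\end{proof}

We draw two consequences of \eqref{eq:stop}. First, if $F$ is the extension of $f$ for $\hat\cB$, then
\begin{equation}\label{eq:coer}
\re\cB(f,\bar f)=\re\hat\cB(F,\bar F)\ge\tfrac12\|F\|_\omega^2\ge\tfrac12\|f\|_\omega^2 .
\end{equation}
Second, let $f\ge0$ be supported on $U$, with $\|f\|_{1,\omega}\lesssim1$. Its extension $F$ for $\hat\cE$ satisfies $\cE_0(F)\le(1+o(1))\cE(f)$. It vanishes on $A'$, which has total weight $\eta$. So the constant in its decomposition \eqref{eq:dec} is $O(\delta)\cE(f)^{1/2}$, and
\[
\|f\|_\omega^2=\langle f,F\rangle\le\big(C\delta+(1+o(1))\|f\|_\omega\big)\cE(f)^{1/2}.
\]
By \eqref{eq:ward}, $\cE(f)\le(1+\eps)\|f\|_\omega^2-\sum|S_{xy}|^2f_xf_y$. We obtain the Nash type inequality
\begin{equation}\label{eq:nash}
\sum_{x,y\in U}\omega_x\omega_y|G_{xy}|^2f_xf_y\le o(1)\|f\|_\omega^2+C\delta\|f\|_\omega .
\end{equation}

\subsection{Controlling the entries}
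\begin{Le}\label{le:q}
Up to the stopping time, $q_x:=\sum_{y\in U}\omega_y|G_{xy}|^4\prec\delta^2$ for all $x\in A$.
\end{Le}
\begin{proof}
Initially $q_x\lesssim N^{-\beta}$, and $q_x\lesssim\eps^2$ as long as \eqref{eq:stop} holds. Put $f_y=|G_{xy}|^2\car_U(y)$ and $k_u=\sum_{y\in U}\omega_yG_{uy}f_y\overline{G_{xy}}$. By \eqref{eq:step},
\[
\Delta_uq_x=-(1+o(1))\omega_uf_u^2-4\re(\xi G_{xu}k_u)+O\Big(\omega_uf_u\sum_{y\in U}\omega_y|G_{uy}|^2f_y\Big).
\]
By \eqref{eq:ward}, the vector $h_y=\sum_uG_{xu}(\E\xi)G_{uy}$ is $O(\eps)$ both in the supremum norm and in $\ell^2(U,\omega)$, hence in $\ell^4(U,\omega)$. By H\"older's inequality, the middle term contributes $O(\eps q_x^{3/4})$ to the drift. As $\|f\|_\omega^2=q_x$, \eqref{eq:nash} shows that the drift is at most
\[
-\tfrac12q_x+C\eps q_x^{3/4}+C\delta q_x^{1/2}\le C'\delta^2 .
\]

By \eqref{eq:near}, the first and last terms contribute $O(N^{-\beta})$ to the variation. In $k_u$, the sites $y$ near $x$ contribute $O(N^{-3\beta/4})$, by H\"older's inequality. The rest, $k'_u$, satisfies $|k'_u|\lesssim\eps^2$ and $\sum_u\omega_u|k'_u|^2\lesssim\eps^4$, by \eqref{eq:ward}. Treating separately the sites $u$ near $x$, we get $\sum_u\omega_u|G_{xu}k_u|^2\lesssim\eps^6=\delta^4$. We conclude by Lemma~\ref{le:mart}.
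\end{proof}

The drift of $D$ is only known to be $O(\|D\|_\infty)$, which is too large to integrate. We correct $D$ so that this drift cancels.

\begin{Le}\label{le:D}
Up to the stopping time, $\|D\|_\infty\prec\delta$.
\end{Le}
\begin{proof}
Let $\cK=(G_{xy}^2\omega_y\car_U(y))_{x,y\in A}$. Its norms on $\ell^\infty$ and on $\ell^2(U,\omega)$ are at most $1+\eps$. On the latter space $\re\cK\le\frac12$ by \eqref{eq:coer}, so $\|(1+\cK)/2\|\le0.9$. Thus the $n$-th power of $(1+\cK)/2$ has norm at most $\min((1+\eps)^n,C\sqrt N\,0.9^n)$ on $\ell^\infty(U)$. Summing over $n$, as in \cite{EKYY}, we find that $\cR=(1-\cK)^{-1}$ has norm $O(\log N)$ on $\ell^\infty(U)$. The same holds on $\ell^\infty(A)$, because $\cR=1+\cK\cR$.

Set $Z=\cR D$, so that $\|Z\|_\infty\prec\eps$, and set $B=G\,\omega Z\car_U\,G$. Then $B_{xx}=Z_x-D_x$. By \eqref{eq:ward}, $|B_{xy}|\prec\eps$ and $\sum_{u\in U}\omega_u|B_{xu}|^2\prec\eps^2$. The increment $h^u=\Delta_uZ$ solves $(1-\cK')h^u=y^u$, where $y^u=D'-Z+\cK'Z$. By \eqref{eq:step},
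\[
y^u_x=-2\xi G_{xu}B_{ux}+\big(-\xi-\omega_uZ_u+\xi^2B_{uu}+O(t^{3/2})\big)G_{xu}^2 .
\]
By \eqref{eq:xi}, the mean of the bracket is $\omega_u(D_u-Z_u+B_{uu})=0$, up to $O(tN^{-\beta/2})$. For a family of vectors write $[h]_j=\max_x(\sum_u|h^u_x|^j)^{1/j}$. We have shown that $[\E y]_1\prec\eps^2$, and Lemma~\ref{le:q} gives $[y]_2\prec\delta$.

Next, \eqref{eq:step} gives
\[
|((\cK'-\cK)h^u)_x|\lesssim t|G_{xu}|^2\|h^u\|_\infty+\sqrt t\,|G_{xu}|\sum_{y\in U}\omega_y|G_{xy}||G_{uy}||h^u_y| .
\]
This is $O(t^{1/4})\|h^u\|_\infty$. In particular $1-\cK'$ is invertible. By the Cauchy--Schwarz inequality in $(u,y)$, the sum over $u$ of the last term is at most
\[
\Big(\sum_{u,y}\omega_y|G_{xy}|^2|h_y^u|^2\Big)^{1/2}\Big(\sum_{u,y}t\omega_y|G_{xu}|^2|G_{uy}|^2\Big)^{1/2}\lesssim[h]_2 .
\]
Hence $[(\cK'-\cK)h]_1\lesssim[h]_2$ and $[(\cK'-\cK)h]_2\lesssim t^{1/8}[h]_2$. Now $h=\cR y+\cR(\cK'-\cK)h$, and $\cR$ does not depend on $u$. Therefore $[h]_2\prec\delta$ and $[\E h]_1\prec\delta$. Lemma~\ref{le:mart} gives $\|Z\|_\infty\prec\delta$, and $D=(1-\cK)Z$.
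\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:law}]
The entry $G_{xy}$ has drift $\lesssim\|D\|_\infty+N^{-\beta/2}\prec\delta$ and variation $\lesssim\max_xq_x\prec\delta^2$. So $G_{xy}-g_{xy}\prec\delta$ up to the stopping time. Together with Lemma~\ref{le:forms}, this shows that with overwhelming probability the process is never stopped, and it proves (1).

Let $\tau=\tr(Q\im G)$ and $h_u=\|Q^{1/2}Ge_u\|^2$. Then $\Delta_u\tau=-\im(\xi(GQG)_{uu})$, with $|(GQG)_{uu}|\le h_u$ and $\sum_u\omega_uh_u\le\tau$. For $\eta\ge N^{1/4}$ we have $h_u\lesssim N^{-1/8}$, by \eqref{eq:H4} if $\Gamma=0$ and by \eqref{eq:ward} otherwise. As long as $\tau\le2$, the drift is thus $\prec\delta$ and the variation is $\lesssim N^{-1/8}$. This proves (2).

For (3), let $U=\emptyset$, and let $f,h$ be functions on $A'$ with $\|f\|_\omega=\|h\|_\omega=1$. Extend $h$ by zero. Let $\sT_0$ and $\sK_0$ be the operators on the weighted site ports with kernels $|g_{ij}|^2$ and $g_{ij}^2$. They see only the site averages of $h$, so $\|\sT_0h\|_\omega+\|\sK_0h\|_\omega\lesssim\sqrt{\eta/\Omega}$. Also $\|\sT_0h\|_{1,\omega}\le\sqrt\eta$.

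The extension $F$ of $f$ for $\hat\cB$ has bounded norm, by \eqref{eq:coer}. Up to errors $\prec\eps$, we thus have $\cB(f,h)=\hat\cB(F,h)=\cB_0(F,h)=\langle f,h\rangle$. This says that $\|\eta\sK\|\prec\eps$.

Now let $f,h$ be real with $\langle1,h\rangle=0$, and let $F=c+F_1+F_2$ be the extension of $f$ for $\hat\cE$. Up to errors $\prec\eps$,
\[
\cE(f,h)=\hat\cE(F,h)=\cE_0(F-c,h)=\langle f,h\rangle-\langle F_1+F_2,\sT_0h\rangle=\langle f,h\rangle .
\]
On the other hand $\cE(f,h)=\langle f,(1-\eta\sT)h\rangle+O(\eps)$, and $\eta\sT1=1+O(\eps)$. Since $\eps\asymp\eta^{-1/3}$ when $\eta\le M^2$, this proves (3).
\end{proof}

\section{Description of the eigenvectors}\label{sec:vec}
\subsection{A Gaussian component}
Let $X$ be as in Theorem~\ref{th:univ}. A uniform variable is the sum of its first binary digits and of an independent uniform remainder. So we may write $X=X'+X''$ with $X',X''$ independent, where $X''_x$ is symmetric with variance $\theta\nu_x$ and $\theta\asymp N^{3/10}$. Until Section~\ref{sec:univ}, we replace $X''$ by a Gaussian variable.

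Let $B_x(s)$, $x\in A$, be independent Brownian motions with variance $\nu_xs$. For $0\le s\le\theta$ put
\[
H(s)=H_0+X'+B(s)-(\theta-s)\nu\alpha,\qquad G_s(\zeta)=(H(s)-\zeta\nu)^{-1},\qquad\eta=\im\zeta .
\]
A function on $A$ has a unique extension $w$ to $\Lambda$ such that $H_0w$ vanishes outside $A$. We identify $L^2(\nu)$ with the space of these extensions. Taking a Schur complement, we find
\begin{equation}\label{eq:spec}
G_s(\zeta)=\sum_j\frac{w_jw_j^T}{\mu_j-\zeta}+\big(H_0|_{\Lambda\setminus A}\big)^{-1},
\end{equation}
where the $\mu_j$ are real and $(w_j)$ is a real orthonormal basis of $L^2(\nu)$. We call them the eigenvalues and eigenvectors of $H(s)$. For a real matrix $Q'\ge0$ we write $Q'(w)=w^*Q'w$. For $K>0$, \eqref{eq:spec} gives
\begin{equation}\label{eq:tail}
\sum_j\frac{Q'(w_j)}{\max(K,|\mu_j|)^2}\le\frac2K\tr\big(Q'\im G_s(iK)\big).
\end{equation}

Proposition~\ref{pro:law} applies to $G_s(\zeta)$ for $|\re\zeta|\le N^{1/2}$: truncate $B_x$ at $N^{-1/4}$ and include the real shifts in the mean of the noise. By continuity, it holds simultaneously for all such $s$ and $\zeta$. By \eqref{eq:spec},
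\[
|G_{xy}(\zeta)-G_{xy}(\zeta+iK)|\le\frac K\eta\max_{u\in A}\im G_{uu}(\zeta+iK).
\]
Taking $K=N^c$, we see that point (1) of the proposition extends to $\eta\gtrsim1$. Hence each unit interval in $[-N^{1/2},N^{1/2}]$ contains $\prec1$ eigenvalues, and their eigenvectors satisfy $\max_A|w_j|\prec1$. By \eqref{eq:norm}, we also have $\sum_y\nu_y|G_{xy}|^n\prec\delta^n$ for $2\le n\le6$. All the quantities whose expectation we take have polynomially bounded moments, by \eqref{eq:H4}, so exceptional events can be ignored.

We use the method of characteristics, as in \cite{vSW}. A \emph{characteristic} is a path $\zeta=i\eta$ with $d\eta=-ds$ and $N^c\le\eta\le N^{1/2}$. Along it, It\^o's formula gives
\begin{equation}\label{eq:flow}
dG=-G\,dB\,G+G\nu DG\,ds,\qquad D_x=G_{xx}-r_x\prec\delta .
\end{equation}
Stochastic integrals, possibly with values in a Hilbert space, are bounded by the Burkholder--Davis--Gundy inequality. Note that $\int\delta^n\,ds/\eta\prec\delta^n$, with the right side evaluated at the endpoint.

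\begin{Le}\label{le:iso}
Follow a characteristic from time $s_0$. Let $Q'\ge0$ be a real matrix known at time $s_0$, and put $\tau=\tr(Q'\im G)$ and $\phi_x=Q'^{1/2}Ge_x$. If $\tau(s_0)+\max_{x\in A}\|\phi_x(s_0)\|\prec1$, then $\tau\prec1$ and $\max_{x\in A}\|\phi_x-\phi_x(s_0)\|\prec\delta$ at all later times.
\end{Le}
\begin{proof}
By scaling, we may assume that the initial quantities are at most $1$. Stop when $\max_x\|\phi_x\|=2$ or $\tau=R$, where $R$ is a very small power of $N$. The Ward identity reads $\sum_y\nu_y\|\phi_y\|^2=\tau/\eta$. By \eqref{eq:flow}, $\phi_x$ has drift $\prec\delta\sqrt R/\eta$. Its quadratic variation has rate
\[
\sum_y\nu_y|G_{xy}|^2\|\phi_y\|^2\prec\delta^2R/\eta+1/\Omega .
\]
So $\|\phi_x-\phi_x(s_0)\|\prec\sqrt R\,\delta$. The drift of $\tau$ is $\prec\delta R/\eta$, and its quadratic variation has rate at most
\[
\sum_y\nu_y\|\phi_y\|^4\lesssim\sum_y\nu_y\big(\|\phi_y(s_0)\|^2+\|\phi_y-\phi_y(s_0)\|^2\|\phi_y\|^2\big)\prec\frac1{\eta(s_0)}+\frac{R^2\delta^2}\eta .
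\]
The elapsed time is at most $\eta(s_0)$. Hence $\tau\prec1$, and with overwhelming probability the process is not stopped. The power defining $R$ being arbitrarily small, the lemma follows.
\end{proof}

From now on, $Q_+=Q+\nu$ and $f=Q-\nu$.

\begin{Le}\label{le:Q}
For $s\ge\theta/2$, $N^c\le\eta\le M^2$ and $G=G_s(i\eta)$,
\[
\max_{x\in A}\|Q_+^{1/2}Ge_x\|+\|Q_+^{1/2}GQ_+^{1/2}\|_\HS+|\tr(Q\im G)-1|\prec\eta^{-1/2}.
\]
\end{Le}
\begin{proof}
Follow the characteristic through this point from time $0$, where $\eta\asymp\theta$. There the third term is $\prec M^{-1}$ by Proposition~\ref{pro:law}, and the first two are $\prec N^{1/16}\theta^{-1/2}$ by \eqref{eq:H4}. Lemma~\ref{le:iso} with $Q'=Q_+$ bounds the first term. Then $Q_+^{1/2}GQ_+^{1/2}$ and $\tr(QG)$ have drift $\prec\delta/\eta$, and quadratic variation at rate at most $\sum_y\nu_y\|\phi_y\|^4\prec\delta^2/\eta$.
\end{proof}

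\subsection{Controlling most eigenvectors}
We measure the deviation of the eigenvectors from Gaussian behavior, and from equidistribution, by
\[
\kappa_{ijkl}=\sum_x\nu_x(w_iw_jw_kw_l)(x)-\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk},\qquad f_{ij}=w_i^Tfw_j .
\]
These are the coordinates of two deterministic symmetric tensors on $L^2(\nu)$. The associated polynomials are $\kappa(w)=\sum_x\nu_xw(x)^4-3\|w\|_\nu^4$ and $f(w)=Q(w)-\|w\|_\nu^2$.

\begin{Le}\label{le:meso}
Let $s\ge\theta-M$. Summing over the eigenvalues of $H(s)$ in $[-M,M]$,
\[
\E\sum\kappa_{ijkl}^2\prec M^{5/3},\qquad\E\sum f_{ij}^2\prec M^{1/2}.
\]
\end{Le}
\begin{proof}
Follow the characteristic that ends at time $s$ with $\eta=M$, starting from $\eta=M^2$. Along it $\delta\asymp\eta^{-1/2}$. Write $W=\im G=\sum_jW_jw_jw_j^T$, where $W_j=\eta/(\mu_j^2+\eta^2)$.

Let $\Psi=\sum_{x,y}\nu_x\nu_yW_{xy}^4$. Initially $\Psi\prec M^{-4}$. Since $W_{xy}^2=\frac12(|G_{xy}|^2-\re G_{xy}^2)$, \eqref{eq:flow} shows that the drift of $\Psi$ is
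\[
\tfrac32\tr\big[(\sT-\re\sK)(\sT^2-\re\sK^2)\big]+4\sum_{x,y}\nu_x\nu_yW_{xy}^3\im(G\nu DG)_{xy}.
\]
The kernels $W^3$ and $G\nu DG$ have norms $\prec\eta^{-3/2}$ and $\prec\eta^{-2}$ in $L^2(\nu\otimes\nu)$. So the second term is $\prec\eta^{-7/2}$. The operators $\eta\sT$ and $\eta\sK$ have Hilbert--Schmidt norm $\prec1$. Replacing the factors one at a time with Proposition~\ref{pro:law}(3), we see that the first term is $\frac32\eta^{-3}$, up to $\prec\eta^{-10/3}$. At $\eta=M$ we thus get
\[
\E\Psi-\tfrac34M^{-2}\prec M^{-7/3}.
\]
The same proposition gives $\sum_jW_j^2=\sum_{x,y}\nu_x\nu_yW_{xy}^2=(2M)^{-1}$, up to $\prec M^{-4/3}$. Expanding the square and using Jensen's inequality,
\begin{align*}
\sum\kappa_{ijkl}^2W_iW_jW_kW_l&=\Psi-6\sum_x\nu_x\Big(\sum_jW_j^2w_j(x)^2\Big)^2+3\Big(\sum_jW_j^2\Big)^2+6\sum_jW_j^4\\
&\le\Psi-3\Big(\sum_jW_j^2\Big)^2+6\sum_jW_j^4 .
\end{align*}
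The leading terms cancel and $\sum_jW_j^4\prec M^{-3}$, so the expectation is $\prec M^{-7/3}$. Since $W_j\ge(2M)^{-1}$ for $|\mu_j|\le M$, the first bound follows.

For the second, let $G^\sharp$ be $G$ or $\bar G$, and set $k_x=(GfG^\sharp)_{xx}$ and $\Phi=\tr(fGfG^\sharp)$. As $-Q_+\le f\le Q_+$, Lemma~\ref{le:Q} gives $|k_x|+|\Phi|\prec\eta^{-1}$. The matrix $Y=Q_+^{1/2}G\nu^{1/2}$ satisfies $YY^*=\eta^{-1}Q_+^{1/2}WQ_+^{1/2}$, so $\|Y\|^2\le\|YY^*\|_\HS\prec\eta^{-3/2}$.

By \eqref{eq:flow}, the drift of $k$ is $\sK k$ or $\sT k$, plus terms containing $D$. The latter are $\prec\delta^3\|Y\|\prec\eta^{-9/4}$. If $G^\sharp=\bar G$, then $\mathsf Ek=\eta^{-1}\tr(fW)\prec\eta^{-3/2}$. So in both cases Proposition~\ref{pro:law}(3) bounds the first part of the drift by $\prec\eta^{-7/3}$ in $L^2(\nu)$. The quadratic variation of $k_x$ has rate
\[
\lesssim\sum_y\nu_y|G_{xy}|^2|(GfG^\sharp)_{yx}|^2\prec\delta^4\|Y\|^2+1/\Omega\prec\eta^{-7/2}.
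\]
Integrating, we get $\|k\|_\nu\prec M^{-2}+\eta^{-5/4}$.

The drift of $\Phi$ is $\sum_x\nu_xk_x^2$, plus terms containing $D$, which are $\prec\delta^2\|YY^*\|_\HS\prec\eta^{-5/2}$. Hence $\E\Phi\prec M^{-3/2}$ at $\eta=M$. Finally, $\sum f_{ij}^2W_iW_j=\tr(fWfW)$ is half the real part of the difference of the two versions of $\Phi$.
\end{proof}

\subsection{Controlling individual eigenvectors}
Lemma~\ref{le:meso} does not yet say that any one $\kappa(w_j)$ is small. We use the last stretch of the Brownian motion to mix the eigenvectors. Put $M_1=M^{11/12}$ and $M_2=M^{1/100}$.

\begin{Pro}\label{pro:vec}
Let $\mathcal W$ be the unit ball of the real span of the eigenvectors of $H(\theta)$ with $|\mu_j|\le M_2$. Then
\[
\E\sup_{w\in\mathcal W}\big(|\kappa(w)|+|f(w)|\big)\prec M_2^{-2}.
\]
\end{Pro}
\begin{proof}
Let $s_0=\theta-M_1$. Let $\Pi$ be the orthogonal projection of $L^2(\nu)$ on the eigenvectors of $H(s_0)$ with eigenvalue in $[-M,M]$. Consider the characteristic from $G=G_{s_0}(i(M_1+M_2))$ to $G_\theta(iM_2)$. If a form $Q'$ satisfies the hypothesis of Lemma~\ref{le:iso}, then $\sup_{\mathcal W}Q'\prec M_2$ by \eqref{eq:tail}. This applies to $Q_+$, to $w\mapsto w(x)^2$ for $x\in A$, and to the following three forms.
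\begin{itemize}
\item $Q'(w)=M_1\langle v,w\rangle_\nu^2$, where $\|v\|_\nu\le1$. Indeed $\tau\le1$, and $Q'(Ge_u)\le M_1\|Ge_u\|_\nu^2\prec1$.
\item $Q'(w)=(\Pi w)(x)^2$, where $x\in A$. Indeed $\tau\le\im G_{xx}$, and $Q'(Ge_u)^{1/2}\prec\sum_{|\mu_j|\le M}|\mu_j-iM_1|^{-1}\prec1$.
\item $Q'(w)=(M/M_1)\,Q_+(w-\Pi w)$. Here $\tau\prec1$ by \eqref{eq:tail} with $K=M$. By Lemma~\ref{le:Q} at $\eta=M$, the form $Q_+$ has norm $\prec M^{1/2}$ on the range of $\Pi$. As $Q_+(Ge_u)\prec1/M_1$, we get $Q'(Ge_u)\prec M^{3/2}/M_1^2\le1$.
\end{itemize}
Consequently, for $w\in\mathcal W$, both $w$ and $\Pi w$ are $\prec M_2^{1/2}$ on $A$, and $Q_+(w-\Pi w)\prec M_2M^{-1/12}$. Therefore
\[
|\kappa(w)-\kappa(\Pi w)|+|f(w)-f(\Pi w)|\prec M_2^2M^{-1/24}\le M_2^{-2}.
\]

Choose measurably $w\in\mathcal W$ maximizing $|\kappa(\Pi w)|$, and let $\chi$ be the sign of $\kappa(\Pi w)$. Let $\E_0$ be the conditional expectation at time $s_0$. Let $w'$ be the copy of $w$ produced by an independent continuation of $B$ after $s_0$. The restriction $\kappa_\Pi$ of the tensor $\kappa$ to the range of $\Pi$ is known at time $s_0$. Hence
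\begin{equation}\label{eq:replica}
\E_0|\kappa(\Pi w)|=\big\langle\kappa_\Pi,\E_0[\chi w^{\otimes4}]\big\rangle\le\|\kappa_\Pi\|_\HS\,\big(\E_0\langle w,w'\rangle_\nu^4\big)^{1/2}.
\end{equation}
By independence, we may treat $w'$ as known at time $s_0$. The first form above then gives $\langle w,w'\rangle_\nu^2\prec M_2/M_1$. By Lemma~\ref{le:meso}, the expectation of \eqref{eq:replica} is $\prec M^{5/6}M_2/M_1\le M_2^{-2}$. The same argument with tensors of order two gives $\E\sup_{\mathcal W}|f(\Pi w)|\prec M^{1/4}(M_2/M_1)^{1/2}\le M_2^{-2}$.
\end{proof}

\section{Applications to eigenvalue statistics: proofs}\label{sec:stat}
\subsection{The loop equations}
Let $G=G_\theta$, $B=B(\theta)$ and $J=M_2^{1/4}$. Write $\langle h\rangle=\sum_x\nu_xh_x$, and set
\[
\gamma_x(\zeta)=G_{xx}(\zeta)-\alpha_x,\qquad m(\zeta)=\langle\gamma(\zeta)\rangle=\sum_j\frac1{\mu_j-\zeta}-\langle\alpha\rangle .
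\]

\begin{Le}\label{le:loop}
The function $m$ satisfies \eqref{eq:loop}.
\end{Le}
\begin{proof}
We write $\approx$ for equality up to an error that is $O(N^{-c})$ in $L^1$, for some $c>0$. By conjugation, we may assume that $\zeta=\zeta_1$ lies in the upper half-plane.

\smallskip\noindent\emph{The covariance of $\gamma$.}
Put $c_j=(\mu_j-\zeta)^{-1}-(\mu_j-\zeta-iJ)^{-1}$. By the local law at $\zeta+iJ$ and by \eqref{eq:tail},
\[
\gamma_x(\zeta)-i-\sum_{|\mu_j|\le M_2}c_jw_j(x)^2\prec J^{-1/2},\qquad\sum_{|\mu_j|\le M_2}|c_j|\prec1 .
\]
The same holds at a second point $\zeta'$, with coefficients $c'_j$, and with $-i$ in place of $i$ if $\im\zeta'<0$. So the covariance of $\gamma(\zeta)$ and $\gamma(\zeta')$ under $\nu$ is $\approx\sum c_jc'_l(2\delta_{jl}+\kappa_{jjll})$. By Proposition~\ref{pro:vec} and polarization, the terms with $\kappa$ are negligible. Also, $\sum c_jc'_j$ differs from $\sum_j(\mu_j-\zeta)^{-1}(\mu_j-\zeta')^{-1}$ by $\prec1/J$. Thus
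\begin{equation}\label{eq:cov}
\langle\gamma(\zeta)\gamma(\zeta')\rangle\approx m(\zeta)m(\zeta')+2\,\frac{m(\zeta)-m(\zeta')}{\zeta-\zeta'} .
\end{equation}
By Cauchy's formula, this may be differentiated in $\zeta'$.

\smallskip\noindent\emph{Integration by parts.}
Let $\partial_x=\partial/\partial B_x$. Then $\E[B_x\Psi]=\theta\nu_x\E\partial_x\Psi$, $\partial_xG_{uv}=-G_{ux}G_{xv}$ and $\partial_xm=-\gamma'_x$. Since $\sum_xB_x$ has variance $\theta$,
\begin{equation}\label{eq:shift}
\E\langle\partial\Psi\rangle\approx0\qquad\text{for }\Psi=F\text{ and }\Psi=m(\zeta)F .
\end{equation}
Put $y_x=B_x/\theta+2\alpha_x\nu_x$ and $\mathcal X(\zeta)=\sum_xy_x\gamma_x(\zeta)+\langle\alpha^2\rangle$. Integrating by parts,
\begin{equation}\label{eq:ibp}
\E[\mathcal X(\zeta)F]=\E\big[-\langle\gamma(\zeta)^2\rangle F+\langle\gamma(\zeta)\,\partial F\rangle\big]=:\mathcal Y(\zeta).
\end{equation}
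We claim that
\begin{equation}\label{eq:second}
\mathcal Y(\zeta)-2\mathcal Y(\zeta+iM)+\mathcal Y(\zeta+2iM)\approx0 .
\end{equation}
Assume this for a moment. At the last two points $\gamma\approx i$, so $\mathcal Y\approx\E F$ there, by \eqref{eq:shift}. Hence $\mathcal Y(\zeta)\approx\E F$. Inserting \eqref{eq:cov} into \eqref{eq:ibp}, we get
\[
\E\Big[(m^2+2m'+1)(\zeta)F-m(\zeta)\langle\partial F\rangle+2\sum_lF_l\,\partial_{\zeta_l}\frac{m(\zeta)-m(\zeta_l)}{\zeta-\zeta_l}\Big]\approx0 .
\]
By \eqref{eq:shift}, $\E[m(\zeta)\langle\partial F\rangle]\approx\E[m'(\zeta)F]$. This gives \eqref{eq:loop}.

\smallskip\noindent\emph{Proof of \eqref{eq:second}.}
We first show that $y_{jj}=w_j^Tyw_j$ is small on average. Evaluate $G$, $\gamma$ and $W=\im G$ at $iM$, and put $\nabla_x=\partial_x+2\alpha_x$. Two integrations by parts give
\[
\E\tr(yWyW)=\sum_{u,v}\nu_u\nu_v\,\E\nabla_u\nabla_vW_{uv}^2+\theta^{-1}\sum_u\nu_u\E W_{uu}^2 .
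\]
A direct computation gives
\begin{align*}
\nabla_u\nabla_v|G_{uv}|^2&=(4\re\gamma_u\re\gamma_v+2\re G_{uv}^2)|G_{uv}|^2,\\
\nabla_u\nabla_vG_{uv}^2&=(4\gamma_u\gamma_v+2G_{uv}^2)G_{uv}^2 .
\end{align*}
As $\re\gamma\prec M^{-1/2}$ and $\|\sK\|\prec M^{-4/3}$, we get $\E\sum_jy_{jj}^2W_j^2\prec M^{-4/3}$.

Translating all spectral parameters by $e\in[0,M]$ amounts to translating $B$ by $-e\nu$. This changes the law of $B$ by at most $M/\sqrt\theta$ in total variation. The integrand in $\mathcal Y$ is $\prec1$, so it suffices to prove \eqref{eq:second} on average over $e$. The translated second difference of $\mathcal X$ equals $\sum_jy_{jj}\varphi(\mu_j-e)$, where
\[
\varphi(\mu)=\frac{-2M^2}{(\mu-\zeta)(\mu-\zeta-iM)(\mu-\zeta-2iM)} .
\]
The average over $e$ of $|\varphi(\mu_j-e)|$ is $\prec M^{1/2}W_j^{3/2}$. Since $\sum_jW_j\prec1$ and $F\prec1$, \eqref{eq:ibp} and the Cauchy--Schwarz inequality bound the average of \eqref{eq:second} by $\prec M^{1/2}M^{-2/3}$.
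\end{proof}

\subsection{The proof of Theorem~\ref{th:univ}}\label{sec:univ}
In the Gaussian model we have
\begin{equation}\label{eq:three}
\begin{gathered}
\E\|Q^{1/2}G(i\sqrt J)Q^{1/2}\|_\HS^2\to0,\qquad\E\tr(Q\im G(iJ))\lesssim1,\\
J^2\,\E\tr\big[(f\im G(iJ))^2\big]\to0 .
\end{gathered}
\end{equation}
The first two bounds come from Lemma~\ref{le:Q}. The last trace is $\sum f_{ij}^2W_iW_j$, with $W_j$ taken at $\eta=J$. The terms with $|\mu_i|,|\mu_j|\le M_2$ have expectation $\prec M_2^{-1}$, by Proposition~\ref{pro:vec} and the bound $\sup_{\mathcal W}Q_+\prec M_2$. The other terms are $\prec J/M_2$, by $f_{ij}^2\le Q_+(w_i)Q_+(w_j)$ and \eqref{eq:tail}. As $M_2=J^4$, \eqref{eq:three} follows.

We now replace $B_x$ by $X''_x$, one site at a time. This is Lindeberg's method, as used in \cite{TV}. Each intermediate model satisfies Proposition~\ref{pro:law}, so $G_{xx}(\zeta)\prec1$ at all the spectral parameters involved. By the rank one formula, this persists when the potential at $x$ varies by $N^{-1/4}$. By \eqref{eq:H4},
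\[
\|Q_+^{1/2}Ge_x\|^2+\|Q_+^{1/2}GQ_+^{1/2}\|\prec N^{1/8}.
\]
Each derivative $\partial_x$ replaces a factor $G$ by $-Ge_xe_x^TG$. So the fourth derivatives of the three traces in \eqref{eq:three} are $\prec N^{1/4}$, and that of the integrand in \eqref{eq:loop} is $\prec1$. The first three moments of $B_x$ and $X''_x$ agree. Hence the expectations change in total by $\prec N(\theta/N)^2N^{1/4}\asymp N^{-3/20}$.

Thus \eqref{eq:loop} and \eqref{eq:three} hold for $G(\zeta)=(H_0+X-\zeta\nu)^{-1}$. Let $\mu_j,w_j$ now refer to this resolvent. By Theorem~\ref{th:BH}, the points $\mu_j/\pi$ converge to $\Sine$.

The matrix $H_0+X$ is almost surely invertible. The points in Theorem~\ref{th:univ}(1) are $1/\pi$ times the reciprocals of the nonzero eigenvalues of $Q^{1/2}G(0)Q^{1/2}$. With $u_j=Q^{1/2}w_j$, \eqref{eq:spec} gives
\[
Q^{1/2}G(0)Q^{1/2}=Q^{1/2}G(i\sqrt J)Q^{1/2}+\sum_j\Big(\frac1{\mu_j}-\frac1{\mu_j-i\sqrt J}\Big)u_ju_j^T .
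\]
By \eqref{eq:three} and \eqref{eq:tail}, the first term and the sum over $|\mu_j|>J$ tend to $0$ in norm, in probability. The Gram matrix of the remaining $u_j$ is $(\delta_{ij}+f_{ij})$, which is $1+o(1)$ in norm by \eqref{eq:three}. Therefore
\[
Q^{1/2}G(0)Q^{1/2}=\sum_{|\mu_j|\le J}\mu_j^{-1}u_ju_j^T+o(1).
\]
By the min-max principle, the nonzero eigenvalues of this sum are $(1+o(1))/\mu_j$. Weyl's inequality then proves point (1).

For point (2), let $G$ be as in Proposition~\ref{pro:law} with $\Gamma\neq0$ and $\eta=N^{1/2}$, and let $\tilde G$ be the same resolvent with $\eta=0$. Put $\tau=\tr(Q\im G)$ and $\tilde\tau=\tr(Q\im\tilde G)$. Since $\eta\nu\lesssim N^{-1/5}\Gamma$, the resolvent and Ward identities give $|\tilde\t\tau-\tau|\lesssim N^{-1/5}\sqrt{\tau\tilde\tau}$. As $\tau\to1$, also $\tilde\tau\to1$, which is point (2). \qed

\subsection{The proof of Theorem~\ref{th:main}}
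We return to the normalization of Section~2. Let $t$ be as in Theorem~\ref{th:OAI}, and put $R=2t^{-1.03}$ and $\epsilon=N^{-1/17}$. Then $R^d\lesssim N^{0.026}$.

Let $\mathcal Q_x$ be the event that, for some value of $V_x$ in $[-1,1]$, there is a unit vector $\phi$ supported within distance $R$ of $x$ with $\|(H-E)\phi\|\le\epsilon$. This event does not depend on $V_x$. It is local, so it has the same probability on $\Lambda$ and on $\Z^d$.

\begin{Le}\label{le:quasi}
For almost every $E\in I_d$, $\P(\mathcal Q_0)\to0$.
\end{Le}
\begin{proof}
On $\Z^d$, write $(H-z)^{-1}_{00}=(u-\Theta(z))^{-1}$, where $u=\lambda V_0$ and the Herglotz function $\Theta$ does not depend on $u$. Let $\varrho_u$ be the spectral measure of $e_0$. We use three facts from rank one perturbation theory \cite{SW,AW}. The measure $\int\varrho_u\,du$ is Lebesgue measure. The singular part of $\varrho_u$ is carried by $\{\Theta(E+i0)=u\}$. Its absolutely continuous part is carried by $\{\im\Theta(E+i0)>0\}$.

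So the set $\{E\in I_d:\Theta(E+i0)\in[-\lambda,\lambda]\}$ is $\varrho_u$-null for $|u|>\lambda$. By the first part of Theorem~\ref{th:OAI}, almost surely it is $\varrho_u$-null for almost every $|u|\le\lambda$ as well. Hence it is Lebesgue null. By Fubini's theorem, for almost every $E\in I_d$, the limit $\Theta(E+i0)$ almost surely exists and lies outside $[-\lambda,\lambda]$. Fix such an $E$.

Let $\phi$ be as in the definition of $\mathcal Q_0$. For the corresponding value of $V_0$, the Ward identity gives $|\phi(0)|^2\le2\epsilon\im(H-E-i\epsilon)^{-1}_{00}$. If $|\phi(0)|^2\ge\epsilon\log N$, it follows that $\dist(\Theta(E+i\epsilon),[-\lambda,\lambda])\le2/\log N$. The probability of this tends to $0$.

Otherwise, restoring the true value of $V_0$ changes $H\phi$ by $O(\sqrt{\epsilon\log N})$. Then the restriction of $H$ to the ball of radius $R$ has an eigenvalue within $O(\sqrt{\epsilon\log N})$ of $E$. By Wegner's estimate, this has probability $\lesssim R^d\sqrt{\epsilon\log N}\to0$.
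\end{proof}

Fix $E$ as in the lemma. We work on the event $\mathcal Z$.

\subsubsection{The metallic state}
Let $T=\Lambda\setminus A$. Let $\Pi$ be the spectral projection on $[0,\epsilon^2]$ of the matrix $\car_TH_0^2\car_T$ acting on $\C^T$, and put $P=1-\Pi$. Then
\[
\|P\car_T\psi\|\le\epsilon^{-1}\|H_0\car_T\psi\|\lesssim\epsilon^{-1}(\|H_0\psi\|+\|\car_A\psi\|),
\]
which gives (H4). For $\beta$ small enough, (H1) and (H2) follow from (b) and (c).

To check (H3), split the Fourier sum for $\mathcal L^+$ at momentum $t^{1/3}$. Since $d\ge3$, this gives $\langle y,\mathcal L^+y\rangle\lesssim t^{-2/3}\|y\|_2^2+t^{1/3}\|y\|_1^2$. If $\mathcal D(f)\le1$ and $\sum_xy_x=0$, (d) then yields
\[
\Big|\sum_xy_xf_x\Big|\le\Big((1+2t^{\kappa_0})\sum_x\frac{y_x^2}{tp_x^2}\Big)^{1/2}+Ct^{1/6}\|y\|_1 .
\]
By the Hahn--Banach theorem, this is the decomposition in (H3), for $\beta$ small enough. So Theorem~\ref{th:univ} applies conditionally on $\mathcal F$. The convergence is uniform on $\mathcal Z$, because that theorem holds for every sequence of states.

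\subsubsection{Removing the projection}
Let $G(z)=(H_\Lambda-E-z)^{-1}$. The matrix $\car_TH_0^2\car_T$ only couples sites at distance at most $2$. By (e), it splits into blocks of diameter at most $R$. Since $H_0\car_T=(H_\Lambda-E)\car_T$, the range of $\Pi$ is supported on sites $x$ for which $\mathcal Q_x$ occurs. The integral of $\im G_{xx}(i\eta)$ over $V_x$ is at most $\pi/\lambda$. So, uniformly in $\eta>0$,
\begin{equation}\label{eq:Pi}
\eta\,\E\big[\car_{\mathcal Z}\|\Pi G(i\eta)\|_\HS^2\big]\le\sum_x\E\big[\car_{\mathcal Q_x}\im G_{xx}(i\eta)\big]\lesssim N\,\P(\mathcal Q_0)=o(N).
\end{equation}
We have $G(0)=G(i/N)(1-iG(0)/N)$, and $\|G(0)\|/N$ is tight by Wegner's estimate. Hence $\|G(0)-PG(0)P\|/N\to0$ in probability. Recall that $\rho\gtrsim N$. By Weyl's inequality and Theorem~\ref{th:univ}(1), the points $\rho(E_j-E)/\pi$ converge to $\Sine$.

\subsubsection{Identifying the density}
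Let $\eta=N^{-3/10}$, $S_1=\eta G(i\eta)$ and $S_2=\eta(H_\Lambda-E-i\eta P)^{-1}$. By Theorem~\ref{th:univ}(2), $\|PS_2P\|_\HS^2=(1+o(1))\eta\rho$ in probability. The variable $\|S_1\|_\HS^2=\eta\im\tr G(i\eta)$ has mean $\pi N\eta\,n_\Lambda(E)$, and $n_\Lambda(E)\lesssim1$ by Wegner's estimate. By interlacing, it changes by $O(1)$ when one $V_x$ is changed. So its standard deviation is $O(\sqrt N)=o(N\eta)$.

By \eqref{eq:Pi}, $n=\|\Pi S_1\|_\HS^2$ is $o(N\eta)$ in probability. We have
\[
S_2=S_1-iS_1\Pi(1+i\Pi S_1\Pi)^{-1}\Pi S_1 ,
\]
and $\Pi S_1\Pi$ has at most $4n$ singular values larger than $1/2$. So $PS_2P-S_1$ is the sum of a matrix of rank at most $4n$ and of a matrix with Hilbert--Schmidt norm $O(\sqrt n)$. Its operator norm is at most $2$, whence $\|PS_2P-S_1\|_\HS^2\lesssim n$. It follows that $\rho/N-\pi n_\Lambda(E)\to0$ in probability. As $\rho\gtrsim N$, this proves point (1) of Theorem~\ref{th:main}.

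Finally, let $d=3$. Changing boundary conditions is a perturbation of rank $O(L^2)$. So the mean eigenvalue counting function of $H_\Lambda$ differs from $N\cN$ by $O(L^2)$, uniformly in the energy. Therefore $n_\Lambda(E)$ differs from the Poisson integral of $d\cN$ at $E+i\eta$ by $O(L^2/(N\eta))=O(L^{-1/10})$. At almost every $E$ the function $\cN$ is differentiable, and then $n_\Lambda(E)\to\cN'(E)$ by Fatou's theorem. This limit is positive by point (1). Since $\cN$ is monotone and differentiable at $E$, point (2) follows. \qed

\end{document}
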